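\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,framed}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\VS}{\mathrm{VS}}
\newcommand{\FN}[1]{\left\|#1\right\|_F}
\newcommand{\TN}[1]{\left\|#1\right\|_2}
\newcommand{\Shrink}{\textnormal{\textsc{Shrink}}}
\newcommand{\Grow}{\textnormal{\textsc{Grow}}}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}

\title{Column Subset Selection for All Ranks at Once}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to \emph{order} the columns of an $m\times n$ matrix $A$ so that, for every $k$, the first $k$ columns form a good subset. Pivoted QR produces an order, but its guarantee is exponential in $k$. Strong rank-revealing QR and volume sampling have polynomial guarantees, but they need $k$ in advance, and their answers for different $k$ are not nested. We give a randomized polynomial-time algorithm that returns one order in which \emph{every prefix is distributed exactly according to volume sampling}. Let $C_k$ contain the first $k$ columns, let $P_{C_k}$ be the projection onto their span, and let $A_k$ be the best rank-$k$ approximation to $A$. Then, for every $k$,
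$$
\E\FN{A-P_{C_k}A}^2\le (k+1)\FN{A-A_k}^2,
$$
which is the best factor possible even for a single $k$. Furthermore, with probability at least $0.8$,
$$
\TN{A-P_{C_k}A}\le \sqrt{10(k+1)n}\;\sigma_{k+1}(A)
\quad\text{and}\quad
\sigma_{\min}(C_k)\ge \frac{\sigma_k(A)}{\sqrt{10n(n-k+1)}}
$$
for all $k\le\operatorname{rank}(A)$ simultaneously. Thus a single pivoted QR factorization reveals every rank within a factor $O(n)$, the worst-case order that Gu and Eisenstat guarantee for one prescribed rank. The same method maintains $k$ columns with the optimal expected error while rows and columns of $A$ are inserted and deleted, exchanging at most one column per update.
\end{abstract}

\section{Introduction}

The Column Subset Selection Problem (CSSP) asks for exactly $k$ columns of a matrix whose span approximates the whole matrix. Boutsidis, Mahoney, and Drineas~\cite{BMD} approached it by combining random sampling with rank-revealing factorizations. In their work, and in the later work that found the optimal Frobenius norm bound, $k$ is part of the input. We study the version in which one answer has to serve every $k$.

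\begin{definition}[The nested CSSP]
Let $A\in\R^{m\times n}$ and $1\le K\le\operatorname{rank}(A)$. Find an ordered list of $K$ columns of $A$ such that, for each $k\le K$, the matrix $C_k$ formed by the first $k$ of them has residual $\|A-P_{C_k}A\|_\xi$ as close as possible to $\|A-A_k\|_\xi$. Here $P_C=CC^+$, $A_k$ is the rank-$k$ truncated singular value decomposition (SVD), and $\xi\in\{2,F\}$.
\end{definition}

\subsection{The difficulty of nesting}

A good set of $k$ columns need not be part of a good set of $k+1$ columns. If the list is extended greedily, the known guarantees lose a constant factor at every step, and for QR with column pivoting an exponential loss does occur~\cite{GE}. The algorithm of Gu and Eisenstat avoids it by exchanging earlier pivots for later ones, which gives up the guarantees at the earlier ranks. To our knowledge, the literature contains no polynomial-time algorithm for the nested CSSP with a polynomial approximation factor in either norm.

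\subsection{The nested CSSP in numerical computing and data analysis}

A rank-revealing factorization is most useful when the rank is unknown. One would like to factor $A$ once and truncate afterwards, at whichever tolerance turns out to be appropriate. In feature selection, an order is a ranking of the features that is valid for every budget. Nesting is also forced when selected columns stand for labeled samples or installed sensors, which cannot be taken back when the budget grows~\cite{GX}. A similar need arises when the data change: the selected features should stay accurate without being replaced wholesale.

\subsection{Our main results}

\emph{Volume sampling} is the distribution $\VS_k(A)$ that picks a set $S$ of $k$ column indices with probability proportional to $\det(A_S^TA_S)$, where $A_S$ consists of the columns indexed by $S$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $A$. Section~\ref{sec:alg} describes our algorithm, and Section~\ref{sec:proof} proves the following theorem.

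\begin{theorem}\label{thm:main}
Let $A\in\R^{m\times n}$ have rank $\rho$, and let $1\le K\le\rho$. There is a randomized algorithm that runs in $O(\min\{mn^2,m^2n\}+n^2K^2)$ time and returns a list of $K$ columns of $A$ such that, for every $k\le K$, the index set of $C_k$ has distribution $\VS_k(A)$. The list has the following properties.
\begin{enumerate}
\item[(a)] For all $1\le k\le K$ and $0\le r\le k$,
$$
\E\FN{A-P_{C_k}A}^2\le\frac{k+1}{k+1-r}\FN{A-A_r}^2,
\qquad
\E\FN{C_k^+A}^2\le k(n-k+1).
$$
\item[(b)] With probability at least $0.8$, for all $1\le k\le K$ simultaneously,
$$
\TN{A-P_{C_k}A}\le\sqrt{10(k+1)\rho}\;\sigma_{k+1},
\qquad
\sigma_{\min}(C_k)\ge\frac{\sigma_k}{\sqrt{10K(n-k+1)}}.
$$
\item[(c)] If $K<\rho$, then with probability at least $0.8$, for all $1\le k\le K$ simultaneously,
$$
\FN{A-P_{C_k}A}\le\sqrt{5\ell(k+1)}\,\FN{A-A_k},
\quad\text{where}\quad
\ell=\min\left\{K,\;1+\ln\frac{\FN{A-A_1}^2}{\FN{A-A_K}^2}\right\}.
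$$
\end{enumerate}
\end{theorem}

For $r=k$, the factor $k+1$ in (a) cannot be improved, even by exhaustive search for a single $k$~\cite{DRVW}. In expectation, then, nesting costs nothing in the worst case. Parts (b) and (c) can be checked in polynomial time, so repetition gives a list that is certain to satisfy them.

To read (b) as a statement about QR, suppose that $K=\rho=n$, and let $A\Pi=QR$ be the factorization with the columns in the computed order. Let $R_{11}^{(k)}$ be the leading $k\times k$ block of $R$, and let $R_{22}^{(k)}$ be the trailing $(n-k)\times(n-k)$ block. By interlacing, $\sigma_i(R_{11}^{(k)})\ge\sigma_{\min}(C_i)$ and $\sigma_j(R_{22}^{(k)})\le\|A-P_{C_{k+j-1}}A\|_2$. Hence (b) gives
\begin{equation}\label{eq:allranks}
\sigma_i\bigl(R_{11}^{(k)}\bigr)\ge\frac{\sigma_i}{\sqrt{10}\,n},
\qquad
\sigma_j\bigl(R_{22}^{(k)}\bigr)\le\sqrt{10}\,n\,\sigma_{k+j}
\qquad\text{for all } k,\ i\le k,\ j\le n-k.
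\end{equation}
Gu and Eisenstat~\cite{GE} obtain such inequalities for one prescribed $k$, with a factor $O(\sqrt{k(n-k)})$.

If the aim is only to reveal the ranks, the running time can be reduced.

\begin{theorem}\label{thm:fast}
\begin{enumerate}
\item[(a)] The conclusion of Theorem~\ref{thm:main}(b), with $20$ in place of $10$, can be obtained in $O\bigl(\min\{mn^2,m^2n\}+n^2K\log(2\sigma_1/\sigma_K)\bigr)$ time.
\item[(b)] If $m\ge n$, then in $O(mn^2)$ time one can order the columns so that, with probability at least $0.8$, we have $\TN{A-P_{C_k}A}\le O(n^{7/2})\,\sigma_{k+1}$ and $\sigma_k\le O(n^{7/2})\,\sigma_{\min}(C_k)$ for all $k<n$.
\end{enumerate}
\end{theorem}

Part (b) has the asymptotic cost of ordinary pivoted QR, whatever the condition number. It uses fast matrix multiplication. Our last theorem lets the matrix change as well as the rank.

\begin{theorem}\label{thm:dynamic}
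Consider a sequence of updates to $(A,k)$, fixed in advance, during which $1\le k\le\operatorname{rank}(A)$. Each update inserts or deletes a column, inserts or deletes a row, or changes $k$ by one. There is an online randomized algorithm, taking polynomial time per update, that maintains a set $S$ with distribution $\VS_k(A)$. At each update at most one index enters $S$ and at most one leaves. When a column is inserted, only that column can enter. When $k$ increases, no index leaves.
\end{theorem}

The bounds of Theorem~\ref{thm:main}(a) therefore hold after every update. For example, suppose that columns arrive one at a time, that only $k$ may be held, and that a rejected or evicted column may never be selected again. The optimal offline factor $k+1$ is still achieved in expectation at every time. The algorithm does use the inner products of all columns seen so far, so this is not a small-space result.

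\section{Background and prior work}

\subsection{Notation and linear algebra}

We write $[n]=\{1,\dots,n\}$, and $S+j$ and $S-i$ for adding and removing one element. Let $v_1,\dots,v_\rho$ be the right singular vectors of $A$, put $\lambda_i=\sigma_i^2$, and set $\sigma_i=0$ for $i>\rho$. We use
$$
\tau_r=\FN{A-A_r}^2=\sum_{i>r}\lambda_i,\qquad
\lambda_J=\prod_{j\in J}\lambda_j,\qquad
e_k=\sum_{J\subseteq[\rho],\,|J|=k}\lambda_J,\qquad
w(S)=\det(A_S^TA_S).
$$
The coordinate vectors are $\mathbf{e}_1,\dots,\mathbf{e}_n$, and $P_{C_0}=0$.

Let $W\subseteq\R^n$ be a $k$-dimensional subspace, and let $U\in\R^{n\times k}$ be an orthonormal basis of $W$. The \emph{determinantal measure} of $W$ is
$$
\mu_W(S)=\det U(S,:)^2,\qquad |S|=k.
$$
It does not depend on the basis, and it equals $\VS_k(U^T)$. The Cauchy--Binet formula gives
\begin{equation}\label{eq:mixture}
\sum_{|S|=k}w(S)=e_k,
\qquad
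\VS_k(A)=\sum_{|J|=k}\frac{\lambda_J}{e_k}\;\mu_{\operatorname{span}\{v_j:\,j\in J\}}.
\end{equation}
This mixture is the basis of the usual sampler for a single $k$~\cite{KT}.

Running times count exact real arithmetic operations and uniform random numbers. As in~\cite{BMD}, an SVD is charged $O(\min\{mn^2,m^2n\})$.

\subsection{Related prior work}

\paragraph{One rank.}
In numerical linear algebra, Hong and Pan~\cite{HP} proved that rank-revealing QR factorizations with a factor $O(\sqrt{k(n-k)})$ exist, and Gu and Eisenstat~\cite{GE} computed them efficiently. See~\cite{Damle,Osinsky} for recent algorithms. In theoretical computer science, Deshpande, Rademacher, Vempala, and Wang~\cite{DRVW} introduced volume sampling and identified the optimal Frobenius norm factor $\sqrt{k+1}$. The algorithm of~\cite{BMD} achieves $O(k\sqrt{\log k})$, and Deshpande and Rademacher~\cite{DR} achieved $\sqrt{k+1}$ in polynomial time. Guruswami and Sinop~\cite{GS} proved the bound for $r<k$.

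\paragraph{Nested selections.}
Pivoted QR~\cite{BG} and adaptive sampling~\cite{DV} return nested sets, with guarantees that are at least exponential in $k$ when exactly $k$ columns are compared with $A_k$. Grigori and Xue~\cite{GX} recently studied incremental selection in stages of sizes $k_1,k_2,\dots$. Their factor for the expected squared error is $\prod_i(1+k_i)$. This is $2^k$ when every prefix is required, and Theorem~\ref{thm:main} replaces it by $k+1$. Table~\ref{tab:prior} summarizes the comparison.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Method} & \textbf{Nested} & \textbf{Norm} & \textbf{Factor}\\
\hline\hline
Strong rank-revealing QR~\cite{GE} & no & $2$ & $O(\sqrt{k(n-k)})$\\
Two-stage sampling~\cite{BMD} & no & $F$ & $O(k\sqrt{\log k})$\\
Volume sampling~\cite{DRVW,DR} & no & $F$ & $\sqrt{k+1}$\\
\hline
Pivoted QR~\cite{BG,GE} & yes & $2$ & $2^k\sqrt{n-k}$\\
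Adaptive sampling~\cite{DV} & yes & $F$ & $\sqrt{(k+1)!}$\ $^*$\\
Multi-stage randomized pivoting~\cite{GX} & yes & $F$ & $2^{k/2}$\ $^*$\\
\hline
Theorem~\ref{thm:main}(a) & yes & $F$ & $\sqrt{k+1}$\ $^*$\\
Theorem~\ref{thm:main}(b) & yes & $2$ & $O(\sqrt{kn})$\\
\hline
\end{tabular}
\caption{Bounds on $\|A-P_{C_k}A\|_\xi/\|A-A_k\|_\xi$. A star marks a root-mean-square bound for each $k$.}
\label{tab:prior}
\end{table}

\paragraph{Monotone couplings.}
Building on Feder and Mihail~\cite{FM}, Lyons~\cite[Theorem 6.2]{Lyons} proved that $\mu_W$ is stochastically dominated by $\mu_{W'}$ when $W\subseteq W'$. Strassen's theorem then shows that the two samples can be coupled so that one contains the other. Borcea, Br\"and\'en, and Liggett~\cite{BBL} proved domination theorems for the larger class of strongly Rayleigh measures, which includes volume sampling. The work closest to ours is that of Shah and Urschel~\cite{SU}. They chain Lyons's couplings along a sequence of nested subspaces to prove that every invertible matrix has a row permutation with polynomial growth in Gaussian elimination. We use the same chaining.

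These arguments prove that couplings exist, by solving a flow problem on exponentially many sets. The lack of an explicit construction is raised in~\cite[Question 2.8]{LyonsICM} and in~\cite{MO}. The main new ingredient here is an explicit coupling that is efficient to sample. We obtain it by making the induction of Feder and Mihail constructive. Their proof selects a coordinate that depends on the event being tested, and we find a random choice of coordinate that works for all events at once. A second ingredient is a maximal inequality, which passes from each rank to all ranks without the loss of a union bound.

\section{A two-stage algorithm for the nested CSSP}\label{sec:alg}

The first stage puts the singular vectors in a random order, which defines nested subspaces $W_1\subset W_2\subset\cdots$. The second stage turns the nested subspaces into nested sets of columns.

\subsection{Detailed description of the algorithm}

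We begin with the coupling subroutine. A probability measure on subsets of $[n]$ is \emph{homogeneous} if all sets in its support have the same size. A \emph{pattern} is an event of the form $\{X: I\subseteq X,\ O\cap X=\emptyset\}$.

\begin{definition}\label{def:order}
For homogeneous measures $\mu$ and $\nu$, write $\mu\sqsubseteq\nu$ if
$$
\mu(f\in X\mid\mathcal P)\le\nu(f\in X\mid\mathcal P)
$$
for every $f\in[n]$ and every pattern $\mathcal P$ that has positive probability under both measures.
\end{definition}

This relation is preserved when both measures are conditioned on the same pattern. Algorithm~1 takes a sample of $\nu$ and returns a subset of it that is a sample of $\mu$.

\begin{framed}
\noindent\textbf{Algorithm 1:} $\Shrink(\mu,\nu,T)$.

\smallskip\noindent\textbf{Input:} measures $\mu\sqsubseteq\nu$ and a set $T$ in the support of $\nu$.

\noindent\textbf{Output:} a set $S\subseteq T$.
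\begin{enumerate}
\item Compute $p_f=\mu(f\in X)$ and $q_f=\nu(f\in X)$ for all $f$. Let $F=\{f:0<p_f<1\}$.
\item If $F=\emptyset$, return $\{f:p_f=1\}$.
\item If some $f\in F$ has $q_f=p_f$, take the first such $f$. Otherwise choose $f\in F$, independently of $T$, with probability
\begin{equation}\label{eq:alpha}
\alpha_f=\frac1Z\cdot\frac{p_f(1-p_f)}{q_f-p_f},
\end{equation}
where $Z$ is the normalizing constant.
\item If $f\in T$, condition both $\mu$ and $\nu$ on $f\in X$. Otherwise condition both on $f\notin X$. Go to step 1.
\end{enumerate}
\end{framed}

The main algorithm takes a set of \emph{checkpoints}, which are the ranks at which an exact sample is wanted. Theorem~\ref{thm:main} uses all the checkpoints $1,\dots,K$. Let $e_k^{(s)}$ be the $k$-th elementary symmetric polynomial of $\lambda_1,\dots,\lambda_s$.

\begin{framed}
\noindent\textbf{Algorithm 2:} nested volume sampling.

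\smallskip\noindent\textbf{Input:} a matrix $A$ of rank $\rho$, and checkpoints $1\le k_1<\dots<k_t=K\le\rho$.

\noindent\textbf{Output:} an ordered list of $K$ columns of $A$.
\begin{enumerate}
\item \textbf{Setup.} Compute $\lambda_1,\dots,\lambda_\rho$ and $v_1,\dots,v_\rho$.
\item \textbf{Ordering the singular vectors.} Start with an empty list. For $s=1,\dots,\rho$, insert $s$ at an independent random position $\theta_s\in[s]$, where
\begin{equation}\label{eq:theta}
\Pr(\theta_s\le k)=\lambda_s\,e_{k-1}^{(s-1)}\big/e_k^{(s)},\qquad 1\le k\le s.
\end{equation}
Let $J_k$ be the set of the first $k$ entries of the final list, and let $W_k=\operatorname{span}\{v_j:j\in J_k\}$.
\item \textbf{Ordering the columns.} Put $S_K=\Shrink(\mu_{W_K},\mu_{\R^n},[n])$. For $j=t-1,\dots,1$, put
$$
S_{k_j}=\Shrink\bigl(\mu_{W_{k_j}},\,\mu_{W_{k_{j+1}}},\,S_{k_{j+1}}\bigr).
$$
List the columns in $S_{k_1}$, then those in $S_{k_2}\setminus S_{k_1}$, and so on, each group in any order.
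\end{enumerate}
\end{framed}

\subsection{Running time analysis}\label{sec:time}

The recurrence $e_k^{(s)}=e_k^{(s-1)}+\lambda_se_{k-1}^{(s-1)}$ lets us carry out the first stage in $O(\rho^2)$ time. Each round of \Shrink{} removes at least one element from $F$, so a call has at most $n$ rounds. By Lemma~\ref{lem:subspace} below, both measures remain determinantal, and a round takes $O(nK)$ time. In the first call $\mu_{\R^n}$ is the point mass at $[n]$, so $q_f=1$ throughout and no basis is needed for it. The total is
\begin{equation}\label{eq:time}
O\bigl(\min\{mn^2,m^2n\}+t\,n^2K\bigr).
\end{equation}

\subsection{Intuition underlying the algorithm}

The obvious way to couple $\mu$ and $\nu$ is to decide one element $f$ at a time, placing it in $S$ with probability $p_f$ and in $T$ with probability $q_f$. But once some element is in $T$ and not in $S$, the two measures have been conditioned differently, and they need no longer be comparable.

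\Shrink{} instead copies the status of $f$ from $T$ to $S$. This keeps the measures comparable, at the price of including $f$ too often, by $q_f-p_f$. The probabilities~\eqref{eq:alpha} make the resulting tilt toward each element equally strong. An equal tilt toward all elements has no effect on a set of fixed size, so the biases cancel exactly.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first prove that \Shrink{} is correct (Lemma~\ref{lem:shrink}) and that it applies to nested subspaces (Lemma~\ref{lem:subspace}). Together with the analysis of the first stage, this identifies the distribution of each prefix (Lemma~\ref{lem:prefix}). We then record the expected errors at one rank (Lemma~\ref{lem:moments}) and bound the expected maximum over all ranks (Lemma~\ref{lem:max}).

\subsection{The coupling}

\begin{lemma}\label{lem:shrink}
Let $\mu\sqsubseteq\nu$, and let $T$ have distribution $\nu$. Then $S=\Shrink(\mu,\nu,T)$ has distribution $\mu$, and $S\subseteq T$.
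\end{lemma}

\begin{proof}
We use induction on $|F|$. If $F$ is empty, then $\mu$ is the point mass at the returned set. Each element of that set has $q_f\ge p_f=1$, and so it lies in $T$.

Suppose that $F$ is not empty, and condition on the element $f$ chosen in step 3. This choice is independent of $T$, so $f\in T$ with probability $q_f$. Given the status of $f$, the set $T$ follows the corresponding conditional measure of $\nu$. Since $0<p_f<1$, the same conditioning is possible for $\mu$. The conditioned measures are again related by $\sqsubseteq$, and their set $F$ is smaller. By induction, $S\subseteq T$, and the distribution of $S$ given $f$ is
$$
\mu^{(f)}=q_f\,\mu(\,\cdot\mid f\in X)+(1-q_f)\,\mu(\,\cdot\mid f\notin X).
$$
The ratio of $\mu^{(f)}$ to $\mu$ is $q_f/p_f$ on sets that contain $f$, and $(1-q_f)/(1-p_f)$ on the others. In both cases,
\begin{equation}\label{eq:tilt}
\mu^{(f)}(X)=\mu(X)\left(1+\frac{q_f-p_f}{p_f(1-p_f)}\bigl(\mathbf 1_{f\in X}-p_f\bigr)\right).
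\end{equation}
If step 3 found an element with $q_f=p_f$, then $\mu^{(f)}=\mu$ and we are done. Otherwise, averaging~\eqref{eq:tilt} with the weights~\eqref{eq:alpha} gives
$$
\Pr(S=X)=\mu(X)\left(1+\frac1Z\sum_{f\in F}\bigl(\mathbf 1_{f\in X}-p_f\bigr)\right).
$$
Let $\mu(X)>0$. Then $\mathbf 1_{f\in X}=p_f$ for every $f\notin F$, so the sum equals $|X|-\sum_{f\in[n]}p_f$. This is zero because $\mu$ is homogeneous.
\end{proof}

\subsection{The distribution of each prefix}

The conditioning formulas in the next lemma are standard~\cite{Lyons}. We include the proof because it also gives the implementation.

\begin{lemma}\label{lem:subspace}
If $W\subseteq W'\subseteq\R^n$, then $\mu_W\sqsubseteq\mu_{W'}$. Given an orthonormal basis of a $d$-dimensional subspace, the marginals of its measure, and a basis for the measure conditioned on one element, can be computed in $O(nd)$ time.
\end{lemma}

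\begin{proof}
Let $U$ be an orthonormal basis of $W$, and let $p$ be the squared norm of row $f$. Thus $p$ is the squared length of the projection of $\mathbf e_f$ onto $W$. After one Householder reflection applied on the right, row $f$ equals $(\sqrt p,0,\dots,0)$.

If $p>0$, let $U_1$ be $U$ with its first column replaced by $\mathbf e_f$. This is an orthonormal basis of
$$
W^{f,1}=(W\cap\mathbf e_f^\perp)\oplus\R\mathbf e_f .
$$
For $S\ni f$, expansion along row $f$ gives $\det U(S,:)^2=p\det U_1(S,:)^2$. For $S\not\ni f$ we have $\det U_1(S,:)=0$.

If $p<1$, let $U_0$ be $U$ with row $f$ set to zero and its first column divided by $\sqrt{1-p}$. This is an orthonormal basis of
$$
W^{f,0}=(I-\mathbf e_f\mathbf e_f^T)W .
$$
For $S\not\ni f$ we have $\det U(S,:)^2=(1-p)\det U_0(S,:)^2$. For $S\ni f$ we have $\det U_0(S,:)=0$.

It follows that $\mu_W(f\in X)=p$, and that the two conditional measures are those of $W^{f,1}$ and $W^{f,0}$. All these computations take $O(nd)$ time. Both maps $W\mapsto W^{f,1}$ and $W\mapsto W^{f,0}$ preserve inclusion. Hence, after conditioning on a common pattern, $\mu_W$ and $\mu_{W'}$ are still the measures of two nested subspaces. The projection of a coordinate vector onto the larger subspace is at least as long, which is the inequality of Definition~\ref{def:order}.
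\end{proof}

\begin{lemma}\label{lem:prefix}
Algorithm 2 is well defined, the sets $S_{k_1},\dots,S_{k_t}$ are nested, and $S_k$ has distribution $\VS_k(A)$ at every checkpoint $k$.
\end{lemma}

\begin{proof}
The right side of~\eqref{eq:theta} equals $\lambda_s\big/\bigl(\lambda_s+e_k^{(s-1)}/e_{k-1}^{(s-1)}\bigr)$. By Newton's inequalities it is nondecreasing in $k$, and it equals $1$ at $k=s$. So~\eqref{eq:theta} defines a distribution.

We claim that, after $s$ insertions, the first $k$ entries of the list form a given $k$-set $J\subseteq[s]$ with probability $\lambda_J/e_k^{(s)}$. We use induction on $s$. If $s\in J$, we need $\theta_s\le k$, and the first $k-1$ old entries must form $J-s$. This has probability
$$
\frac{\lambda_se_{k-1}^{(s-1)}}{e_k^{(s)}}\cdot\frac{\lambda_{J-s}}{e_{k-1}^{(s-1)}}=\frac{\lambda_J}{e_k^{(s)}}.
$$
If $s\notin J$, we need $\theta_s>k$, and the first $k$ old entries must form $J$. This has probability $\bigl(e_k^{(s-1)}/e_k^{(s)}\bigr)\bigl(\lambda_J/e_k^{(s-1)}\bigr)$, which proves the claim. In particular, $\Pr(J_k=J)=\lambda_J/e_k$.

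Now condition on the first stage. By Lemmas~\ref{lem:shrink} and~\ref{lem:subspace} and downward induction, the sets $S_{k_j}$ are nested and $S_{k_j}$ has distribution $\mu_{W_{k_j}}$. Averaging over the first stage and using~\eqref{eq:mixture} completes the proof.
\end{proof}

\subsection{Expected errors at one rank}

The first bound below is due to~\cite{DRVW,GS}. The other two follow from the same double counting; compare~\cite{AB} and the exchange formula in~\cite{GE}.

\begin{lemma}\label{lem:moments}
Let $1\le k\le\rho$, let $S$ have distribution $\VS_k(A)$, and put $C=A_S$. Then, for $0\le r\le k$,
\begin{align}
\E\FN{A-P_CA}^2&\le\frac{k+1}{k+1-r}\,\tau_r,\label{eq:m1}\\
\E\FN{C^+}^2&\le(n-k+1)\sum_{i\le k}\lambda_i^{-1},\label{eq:m2}\\
\E\FN{C^+A}^2&\le k(n-k+1).\label{eq:m3}
\end{align}
\end{lemma}

\begin{proof}
Let $a_j$ be the $j$-th column of $A$, and let $w(S)>0$. The squared distance from $a_j$ to the span of $C$ is $w(S+j)/w(S)$ for $j\notin S$. Every $(k+1)$-set has the form $S+j$ in $k+1$ ways, so
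$$
\E\FN{A-P_CA}^2\le(k+1)\,e_{k+1}/e_k.
$$
Every $(k+1)$-subset of $[\rho]$ has at least $k+1-r$ elements larger than $r$. Therefore $(k+1-r)e_{k+1}\le\tau_re_k$, which proves~\eqref{eq:m1}.

For $i\in S$, let $z_i^T$ be the corresponding row of $C^+$. The vector $z_i$ lies in the span of $C$, is orthogonal to the columns in $S-i$, and satisfies $z_i^Ta_i=1$. Hence the distance from $a_i$ to the span of $A_{S-i}$ is $1/\TN{z_i}$, and the distance from $a_j$ to that span is at least $|z_i^Ta_j|/\TN{z_i}$. Thus
$$
\TN{z_i}^2=\frac{w(S-i)}{w(S)},\qquad
(z_i^Ta_j)^2\le\frac{w(S-i+j)}{w(S)}\quad(j\notin S).
$$
The first identity gives $\E\FN{C^+}^2\le(n-k+1)e_{k-1}/e_k$. Every $(k-1)$-subset of $[\rho]$ misses some $i\le k$, so $e_{k-1}\le e_k\sum_{i\le k}\lambda_i^{-1}$. This proves~\eqref{eq:m2}. Finally, every $k$-set has the form $S-i+j$ in $k(n-k)$ ways, and the columns in $S$ contribute exactly $k$ to $\FN{C^+A}^2$. This proves~\eqref{eq:m3}.
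\end{proof}

\subsection{Bounding the errors at all ranks}

A union bound over the ranks would lose a factor $K$ in the squared errors. We avoid this loss as follows. The bound~\eqref{eq:m1} is large relative to $(k+1)\sigma_{k+1}^2$ only when many singular values are close to $\sigma_{k+1}$. In that case the error at one rank controls the errors at many later ranks, because the sets are nested.

\begin{lemma}\label{lem:max}
Let $\mathcal K$ be the set of checkpoints. The output of Algorithm 2 satisfies
\begin{align}
\E\max_{k\in\mathcal K\cup\{0\},\ k<\rho}\ \frac{\FN{A-P_{C_k}A}^2}{(k+1)\lambda_{k+1}}&\le\rho,\label{eq:x1}\\
\E\max_{k\in\mathcal K}\ \frac{\lambda_k\FN{C_k^+}^2}{n-k+1}&\le K.\label{eq:x2}
\end{align}
If $\mathcal K=[K]$ and $K<\rho$, then, with $\ell$ as in Theorem~\ref{thm:main},
\begin{equation}\label{eq:x3}
\E\max_{k\in[K]}\ \frac{\FN{A-P_{C_k}A}^2}{(k+1)\tau_k}\le\ell.
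\end{equation}
\end{lemma}

\begin{proof}
Let $x_1\ge\dots\ge x_N\ge0$ and $0=b_0<b_1\le\dots\le b_N$. For every $h$ we have $x_hb_h=\sum_{j\le h}x_h(b_j-b_{j-1})$, and therefore
\begin{equation}\label{eq:abel}
\max_hx_hb_h\le\sum_{j=1}^Nx_j(b_j-b_{j-1}).
\end{equation}

For~\eqref{eq:x1}, list the ranks in the maximum as $0=r_1<\dots<r_N$. Take
$$
x_j=\frac{\|A-P_{C_{r_j}}A\|_F^2}{r_j+1},\qquad b_j=\frac1{\lambda_{r_j+1}}.
$$
The $x_j$ are nonincreasing because the column sets are nested. By Lemma~\ref{lem:prefix} and~\eqref{eq:m1}, $\E x_j\le\sum_{i>r_j}\lambda_i$; for $r_1=0$ this is an identity. Let $j(i)$ be the largest $j$ with $r_j<i$. Taking expectations in~\eqref{eq:abel} and exchanging the sums gives
$$
\E\max_hx_hb_h\le\sum_{i=1}^{\rho}\lambda_i\sum_{j\le j(i)}(b_j-b_{j-1})
=\sum_{i=1}^\rho\frac{\lambda_i}{\lambda_{r_{j(i)}+1}}\le\rho.
$$

For~\eqref{eq:x2}, list the checkpoints in decreasing order, $K=r_1>\dots>r_N$. Take
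$$
x_j=\frac{\|C_{r_j}^+\|_F^2}{n-r_j+1},\qquad b_j=\lambda_{r_j}.
$$
The quantity $\FN{C^+}^2$ is the sum, over the columns of $C$, of the inverse squared distance to the span of the other columns. It decreases when columns are removed, so the $x_j$ are nonincreasing. By~\eqref{eq:m2}, $\E x_j\le\sum_{i\le r_j}\lambda_i^{-1}$. Now let $j(i)$ be the largest $j$ with $r_j\ge i$. As before,
$$
\E\max_hx_hb_h\le\sum_{i=1}^K\frac{\lambda_{r_{j(i)}}}{\lambda_i}\le K.
$$

For~\eqref{eq:x3}, take $x_k=\FN{A-P_{C_k}A}^2/(k+1)$ and $b_k=1/\tau_k$ for $k\in[K]$. Since $\E x_k\le\tau_k$, the expected maximum is at most $1+\sum_{k=2}^K(1-\tau_k/\tau_{k-1})$. Each summand is at most $1$, and also at most $\ln(\tau_{k-1}/\tau_k)$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:main}}

Run Algorithm 2 with the checkpoints $1,\dots,K$. The running time is given by~\eqref{eq:time}, and the distribution of each prefix by Lemma~\ref{lem:prefix}. Part (a) consists of~\eqref{eq:m1} and~\eqref{eq:m3}.

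By Markov's inequality, the maximum in~\eqref{eq:x1} exceeds $10\rho$ with probability at most $0.1$, and the maximum in~\eqref{eq:x2} exceeds $10K$ with probability at most $0.1$. Outside these two events, part (b) follows from $\TN{\cdot}\le\FN{\cdot}$ and $\sigma_{\min}(C_k)=1/\|C_k^+\|_2$. The case $k=\rho$ is not covered by~\eqref{eq:x1}, but there the selected columns span the range of $A$ and the residual is zero. Part (c) follows from~\eqref{eq:x3} and Markov's inequality. \qed

\section{Proof of Theorem~\ref{thm:fast}}

\subsection{Checkpoints at the scales of the spectrum}

Group the indices $i\in[K]$ by the value of $\lfloor\log_2(\lambda_1/\lambda_i)\rfloor$, and use the last index of each group as a checkpoint. There are at most $1+2\log_2(\sigma_1/\sigma_K)$ groups, so~\eqref{eq:time} gives the stated running time. With probability at least $0.8$, the maxima in~\eqref{eq:x1} and~\eqref{eq:x2} are at most $10\rho$ and $10K$.

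Let $k\le K$ be a rank that is not a checkpoint, and let $k'<k<k''$ be its neighbors in $\mathcal K\cup\{0\}$. The indices $k'+1$, $k$, $k+1$, and $k''$ lie in one group. By the monotonicity used in Lemma~\ref{lem:max},
$$
\frac{\FN{A-P_{C_k}A}^2}{k+1}\le10\rho\lambda_{k'+1}\le20\rho\lambda_{k+1},
\qquad
\frac{\FN{C_k^+}^2}{n-k+1}\le\frac{10K}{\lambda_{k''}}\le\frac{20K}{\lambda_k}.
$$
This proves part (a). \qed

\subsection{Two levels of checkpoints}

Complete the right singular vectors to an orthogonal matrix $V=[v_1,\dots,v_n]$. Let $V_k$ contain its first $k$ columns, and now let $W_k$ be the range of $V_k$. For a set $S_k$ of $k$ indices, let
$$
\beta_k=\TN{V_k(S_k,:)^{-1}}=\max_{0\ne x\in W_k}\frac{\TN{x}}{\TN{x_{S_k}}},\qquad\beta_0=1.
$$
It suffices to make every $\beta_k$ at most $O(n^{7/2})$. Indeed, $C_k^TC_k\succeq\lambda_kV_k(S_k,:)V_k(S_k,:)^T$, so $\sigma_{\min}(C_k)\ge\sigma_k/\beta_k$. Also, as in~\cite{BMD}, let $E$ be the matrix that selects the columns $S_k$, and put $M=E(V_k^TE)^{-1}V_k^T$. Then $A_kM=A_k$ and $\TN M=\beta_k$, so
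$$
\TN{A-P_{C_k}A}\le\TN{A-AM}=\TN{(A-A_k)(I-M)}\le(1+\beta_k)\sigma_{k+1}.
$$

\paragraph{The construction.}
Let $h=\lceil n^{2/3}\rceil$. Choose $O(n^{1/3})$ coarse checkpoints from $0$ to $n$, with gaps of at most $h$. Run the second stage of Algorithm 2 on the subspaces $W_k$ at these checkpoints, with $S_0=\emptyset$.

For consecutive coarse checkpoints $a<b$, put $D=S_b\setminus S_a$ and
$$
Y_k=\{x_D:\ x\in W_k,\ x_{S_a}=0\}\subseteq\R^D,\qquad a<k\le b.
$$
Restriction to $S_a$ is a bijection on $W_a$, and restriction to $S_b$ is a bijection on $W_b$. Hence the nested subspaces $Y_k$ have dimensions $k-a$. Run the second stage on all of them. This gives nested sets $B_k\subseteq D$, and we put $S_k=S_a\cup B_k$.

\paragraph{The error.}
Let $\gamma_k=\max_{0\ne y\in Y_k}\TN y/\TN{y_{B_k}}$. Given $x\in W_k$, let $x'\in W_a$ agree with $x$ on $S_a$, and put $z=x-x'$. Then $\TN{x'}\le\beta_a\TN{x_{S_k}}$. The vector $z$ lies in $W_k\subseteq W_b$ and vanishes on $S_a$, so
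$$
\TN z\le\beta_b\TN{z_D}\le\beta_b\gamma_k\TN{z_{B_k}}\le\beta_b\gamma_k(1+\beta_a)\TN{x_{S_k}}.
$$
Therefore $\beta_k\le3\beta_a\beta_b\gamma_k$.

Apply~\eqref{eq:m2} to matrices with orthonormal rows. It gives $\E\beta_a^2\le n^2$ at each coarse checkpoint and, after conditioning on the coarse sets, $\E\gamma_k^2\le h^2$. The sum of all these squares has expectation $O(n^{1/3}n^2+nh^2)=O(n^{7/3})$. With probability at least $0.8$, all the coarse $\beta_a$ and all the $\gamma_k$ are thus $O(n^{7/6})$, and every $\beta_k$ is $O(n^{7/2})$.

\paragraph{The running time.}
Block Gaussian elimination on $V$, with its rows grouped by the coarse sets, takes $O(n^3)$ time. The leading columns of its pivot blocks span the subspaces $Y_k$. Each of the $O(n^{1/3})$ blocks is then ordered in $O(h^4)=O(n^{8/3})$ time.

For the coarse calls to \Shrink, represent each subspace by its orthogonal projector $P$. The initial projectors take $O(n^3)$ time in total. By the proof of Lemma~\ref{lem:subspace}, the marginals are the diagonal entries of $P$, and conditioning on $f\in X$ or on $f\notin X$ replaces $P$ by
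$$
P-\frac{P\mathbf e_f\mathbf e_f^TP}{P_{ff}}+\mathbf e_f\mathbf e_f^T
\qquad\text{or}\qquad
P+\frac{(I-P)\mathbf e_f\mathbf e_f^T(I-P)}{1-P_{ff}}-\mathbf e_f\mathbf e_f^T,
$$
respectively. Keep these rank-two updates in factored form, and apply them only once every $h$ rounds. A round needs the current diagonal and one current column, which cost $O(nh)$. Two $h\times h$ matrices can be multiplied in $O(h^{5/2})$ time~\cite{CW}, so applying a batch costs $O((n/h)^2h^{5/2})$. One call therefore takes $O(n^2h+n^3h^{-1/2})=O(n^{8/3})$ time. There are $O(n^{1/3})$ calls, and the SVD costs $O(mn^2)$. This proves part (b). \qed

\section{Proof of Theorem~\ref{thm:dynamic}}

Here we apply \Shrink{} to volume sampling directly, and we also use it in the opposite direction. Let $\bar\mu$ be the distribution of the complement of a sample of $\mu$. If $\mu\sqsubseteq\nu$, then $\bar\nu\sqsubseteq\bar\mu$. By Lemma~\ref{lem:shrink},
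$$
\Grow(\mu,\nu,S)=[n]\setminus\Shrink(\bar\nu,\bar\mu,[n]\setminus S)
$$
turns a sample $S$ of $\mu$ into a sample of $\nu$ that contains $S$.

\subsection{Rank-one changes of the Gram matrix}

For a positive semidefinite matrix $L$ and $k\le\operatorname{rank}(L)$, let $\VS_k[L]$ be the measure on $k$-sets proportional to $\det L(S,S)$. Thus $\VS_k(A)=\VS_k[A^TA]$. These measures are strongly Rayleigh~\cite{BBL,AOR}. We need only the following consequence.

\begin{fact}[\cite{BBL,AOR}]\label{fact:neg}
Condition $\VS_k[L]$ on any pattern of positive probability. Then, for all distinct $i$ and $j$, we have $\Pr(i,j\in X)\le\Pr(i\in X)\Pr(j\in X)$.
\end{fact}

\begin{lemma}\label{lem:rankone}
Let $L$ and $L'=L-uu^T$ be positive semidefinite, where $u=0$ is allowed, and let $1\le k\le\operatorname{rank}(L)$. Then $\VS_{k-1}[L']\sqsubseteq\VS_k[L]$. For this pair, \Shrink{} and \Grow{} run in polynomial time.
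\end{lemma}

\begin{proof}
The matrix
$$
\widetilde L=\begin{pmatrix}1&u^T\\u&L\end{pmatrix},
$$
indexed by $\{0\}\cup[n]$, is positive semidefinite. For $S\subseteq[n]$, taking a Schur complement gives $\det\widetilde L(S+0,S+0)=\det L'(S,S)$. Let $X$ have distribution $\VS_k[\widetilde L]$. Given $0\in X$, the set $X-0$ has distribution $\VS_{k-1}[L']$. Given $0\notin X$, the set $X$ has distribution $\VS_k[L]$. Both events have positive probability, since $\operatorname{rank}(L)\ge k$ and $\operatorname{rank}(L')\ge k-1$. For any pattern $\mathcal P$ on $[n]$ that is possible under both measures, Fact~\ref{fact:neg} gives
$$
\Pr(f\in X\mid\mathcal P,\,0\in X)\le\Pr(f\in X\mid\mathcal P,\,0\notin X).
$$
This is the required inequality.

Under $\VS_k[L]$, a possible pattern $(I,O)$ has probability proportional to $\det L(I,I)$ times the sum of the principal minors of order $k-|I|$ of one matrix. That matrix is the Schur complement of $L(I,I)$ in $L$, with the indices $O$ deleted. The sum is, up to sign, a coefficient of its characteristic polynomial. The same holds for $L'$, so all the conditional marginals can be computed in polynomial time.
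\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:dynamic}}

We treat each kind of update in turn. Every call below is justified by Lemma~\ref{lem:rankone}, and it removes or adds exactly one index.

\paragraph{Changing $k$.}
Take $u=0$. Use \Shrink{} to decrease $k$ and \Grow{} to increase it. Starting from the empty set, this also produces the initial sample.

\paragraph{Inserting or deleting a column.}
Let the matrix be $B$ without the column and $[B,a]$ with it. A zero column is never selected and needs no action. For $a\ne0$, put $L=B^TB$, $u=B^Ta/\TN a$, and $L'=L-uu^T$. Let $\pi$ be the probability that $\VS_k([B,a])$ selects $a$. If it does, the other indices follow $\VS_{k-1}[L']$. If it does not, the set follows $\VS_k[L]$.

On insertion, keep $S$ with probability $1-\pi$. Otherwise shrink $S$ to a sample of $\VS_{k-1}[L']$ and add the new column. On deletion, keep $S$ if it does not contain the deleted column. Otherwise remove that column and grow the remainder to a sample of $\VS_k[L]$.

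\paragraph{Inserting or deleting a row.}
Let $u^T$ be the row, and let $L$ and $L'=L-uu^T$ be the Gram matrices with and without it. The measure $\VS_{k-1}[L']$ lies below both $\VS_k[L]$ and $\VS_k[L']$ in the relation $\sqsubseteq$. Shrink to it from the old measure, and grow from it to the new one. \qed

\medskip
In the online example after Theorem~\ref{thm:dynamic}, the rank $\rho$ is at first smaller than $k$. During this period we maintain a sample of $\VS_\rho$. A column that increases the rank is simply added, since it multiplies all the nonzero volumes by the same factor.

Repeated use of \Grow{} also gives a second polynomial-time algorithm with the guarantees (a)--(c) of Theorem~\ref{thm:main}. It is slower than Algorithm 2, but it computes no singular vectors, and it emits the pivots one at a time without knowing $K$.

Several questions remain open. We do not know a deterministic polynomial-time algorithm that achieves~\eqref{eq:allranks}, or how far the factor $\ell$ in Theorem~\ref{thm:main}(c) can be reduced. The entries of $C_k^+A$ are bounded here by a polynomial, whereas~\cite{GE} bounds them by a constant at its one rank. We have also not analyzed the algorithms in floating-point arithmetic.

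\end{document}
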